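# String topology determines the rational homotopy type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how much of a closed simply connected manifold is remembered by its Chas–Sullivan product. On chains, the product carries exactly the same information as the associative cochain algebra. Over the rationals it is a complete invariant of the rational homotopy type. Over the integers it determines the homotopy type up to finite ambiguity, and some ambiguity remains even over the sphere spectrum. On homology, the rational Batalin–Vilkovisky algebra recognizes every formal manifold up to rational equivalence. We also compute this algebra for a family of 27-manifolds with infinitely many rational homotopy types, and find that it is constant.

**Contents**

1. Introduction
2. The cochain algebra as a quotient of the loop algebra
3. Rational and integral homotopy types
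4. Loop algebras of Stiefel manifolds and of a sphere bundle
5. The Lie bracket and formality
6. A family of Lie algebras with one outer derivation
7. BV algebra structure on the loop homology of $M_t$

References

## §1 Introduction

Chas and Sullivan [7] equipped the loop homology $\mathbb H_*(LM)=H_{*+d}(LM)$ of a closed oriented $d$-manifold with a commutative product and an operator $\Delta$ of degree 1. These form a Batalin–Vilkovisky (BV) algebra, whose Lie bracket is defined by
$$\Delta(ab)=\Delta(a)\,b+(-1)^{|a|}a\,\Delta(b)+(-1)^{|a|}\{a,b\}.\tag{1-1}$$
Tamanoi [26] computed this algebra for complex Stiefel manifolds and identified it with the Poisson algebra of an odd symplectic form.

Behind such computations stands the question of how fine an invariant of $M$ string topology is. Upper bounds are well understood. The product is a homotopy invariant by Cohen, Klein and Sullivan [9], and so are the chain level operations of Bianchi [3]. (The coproduct is not, for lens spaces [24]. We do not consider it here.) Much less is known from below. Mukilraj [23] recently showed that, among compact Lie groups with exterior homology, loop homology determines the exponents, while the integral BV algebra of $\mathrm{SU}(n+1)$ is that of a product of spheres. We know of no earlier theorem that recovers the homotopy type of a general manifold from its string topology, even rationally. This paper proves such a theorem and finds its limits.

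All manifolds are closed, smooth and simply connected. Let $R$ be a field, the ring $\mathbb Z$, or the sphere spectrum $\mathbb S$. The loop product comes from an associative ($A_\infty$) algebra $\mathcal S(M;R)$, which we call the *loop algebra*. For $R=\mathbb S$ it is the ring spectrum $LM^{-TM}$ of Cohen and Jones [8]. An equivalence of loop algebras is not required to respect constant loops, evaluation, or the circle action.

**Theorem A.** *The loop algebras $\mathcal S(M;R)$ and $\mathcal S(M';R)$ are equivalent if and only if the cochain algebras $C^*(M;R)$ and $C^*(M';R)$ are equivalent as associative algebras. Every equivalence of the former induces one of the latter.*

**Theorem B.** (1) *$\mathcal S(M;\mathbb Q)\simeq\mathcal S(M';\mathbb Q)$ if and only if $M$ and $M'$ have the same rational homotopy type.*

(2) *For a given $M$, the manifolds $M'$ with $\mathcal S(M';\mathbb Z)\simeq\mathcal S(M;\mathbb Z)$ fall into finitely many homotopy types. If $d\ge5$, those for which the induced isomorphism of cohomology preserves the rational Pontrjagin classes fall into finitely many diffeomorphism types.*

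Theorem A rests on an intrinsic description of the kernel of evaluation. The passage from it to (1) is the theorem of Campos, Petersen, Robert-Nicoud and Wierstra [6]. For (2) we prove an integral counterpart of their theorem: the associative algebra $C^*(X;\mathbb Z)$ determines a simply connected finite complex $X$ up to finite ambiguity. For comparison, Mandell [22] recovers $X$ exactly, but from the full $E_\infty$ structure.

The ambiguity in (2) cannot be removed.

**Theorem C.** (1) *For $1\le k\le n$, the Stiefel manifold $\mathrm{SU}(n+1)/\mathrm{SU}(k)$ and $S^{2k+1}\times S^{2k+3}\times\dots\times S^{2n+1}$ have equivalent loop algebras over $\mathbb Z$.*

(2) *There is a 10-manifold that is not homotopy equivalent to $S^3\times S^7$ but has the same loop algebra over $\mathbb S$.*

Finally we ask how much of Theorem B survives on homology.

**Theorem D.** (1) *Suppose that $M$ is formal and that there is an isomorphism $\mathbb H_*(LM;\mathbb Q)\cong\mathbb H_*(LM';\mathbb Q)$ preserving product and bracket. Then $M'$ has the rational homotopy type of $M$.*

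(2) *There are infinitely many 27-manifolds, no two rationally equivalent, whose rational loop homologies are isomorphic as BV algebras.*

Thus the chain level product sees every rational invariant, whereas the product, bracket and circle action on homology can together miss a continuous modulus.

The manifolds in (2) are built from potentials in the sense of Ginzburg [14]. Their homotopy Lie algebras are higher order relatives of the Yang–Mills algebras. As in the work of Herscovich and Solotar [16] on those algebras, we study them through a free commutator ideal.

Sections 2, 3 and 4 prove Theorems A, B and C, and section 5 proves Theorem D (1). Section 6 constructs the Lie algebras, and section 7 computes the BV algebras of the corresponding manifolds.

## §2 The cochain algebra as a quotient of the loop algebra

Algebras are unital. When $R$ is discrete, they may be taken to be differential graded algebras, and an equivalence is a zigzag of quasi-isomorphisms.

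The loop groups $\Omega_mM$ form a bundle of groups over $M$ with total space $LM$. The loop algebra $\mathcal S(M;R)$ is the algebra of derived sections of the bundle of group algebras $R[\Omega_mM]$. For discrete $R$, its homology is $\mathbb H_*(LM;R)$ with the loop product. Write $CH^*(A)$ for the Hochschild cochain algebra, that is, the derived endomorphism algebra of the bimodule $A$. There are equivalences of algebras
$$\mathcal S(M;R)\simeq CH^*(R[\Omega M])\simeq CH^*(C^*(M;R)).\tag{2-1}$$
See [20, 21] for the first and [4, 8, 12] for the second, which uses simple connectivity.

The sections of the constant bundle $R$ form $C^*(M;R)$. The unit and augmentation of the group algebras therefore give algebra maps
$$C^*(M;R)\xrightarrow{\ \iota\ }\mathcal S(M;R)\xrightarrow{\ \mathrm{ev}\ }C^*(M;R),\qquad \mathrm{ev}\circ\iota=\mathrm{id}.\tag{2-2}$$
Since $M$ is a finite complex, all of this commutes with change of $R$.

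**Lemma 2-1.** *Over a field, a class $u\in\mathbb H_{-j}(LM)$ lies in the kernel of $\mathrm{ev}$ if and only if $u\cdot\mathbb H_{j-d}(LM)=0$.*

*Proof.* Since $LM$ is connected, $\mathbb H_{-d}=H_0(LM)$ is one dimensional. The surjection $\mathrm{ev}:\mathbb H_{-d}\to H^d(M)$ is thus an isomorphism. So for $v\in\mathbb H_{j-d}$ we have $uv=0$ exactly when $\mathrm{ev}(u)\,\mathrm{ev}(v)=0$. The classes $\mathrm{ev}(v)$ fill out $H^{d-j}(M)$, and Poincaré duality gives the claim. ∎

*Proof of Theorem A.* An equivalence of cochain algebras gives one of loop algebras by (2-1). Conversely, let $\Phi:\mathcal S(M;R)\to\mathcal S(M';R)$ be an equivalence, and consider the algebra map
$$\Psi=\mathrm{ev}\circ\Phi\circ\iota:\ C^*(M;R)\to C^*(M';R).$$

Suppose that $R$ is a field. The manifolds have the same dimension, because $-d$ is the lowest degree of loop homology. By Lemma 2-1, $\Phi_*$ carries $\ker\mathrm{ev}$ onto $\ker\mathrm{ev}$. By (2-2), $\Psi_*$ is the induced isomorphism of the quotients.

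For $R=\mathbb Z$ or $\mathbb S$, it follows that $\Psi$ becomes an equivalence over every $\mathbb F_p$. Its cone is a finite complex, or a finite spectrum, with no mod $p$ homology for any $p$. The cone is therefore contractible. ∎

## §3 Rational and integral homotopy types

We need the theorem of [6] together with control of the induced map on homology. We recall their argument in the case at hand. Our reference for rational homotopy theory is [11].

**Proposition 3-1** ([6]). *Let $X,Y$ be simply connected finite complexes. An isomorphism of rational homology that comes from an equivalence of associative cochain algebras is induced by an equivalence $X_{\mathbb Q}\simeq Y_{\mathbb Q}$.*

*Proof.* Let $(\mathbb L(V),\partial)$ and $(\mathbb L(V'),\partial')$ be the minimal Quillen models. Their enveloping algebras are dual to the bar constructions on the minimal $A_\infty$ models of the cochain algebras. We thus have an isomorphism $(T(V),\partial)\cong(T(V'),\partial')$ whose linear part is the given map. Use the linear part to identify $V'$ with $V$.

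Let $F^k$ denote the derivations of $T(V)$ that raise word length by at least $k$. This filtration is finite in each degree. We now have $\partial'=e^{\operatorname{ad}\xi}\partial$ for some $\xi\in F^1$ of degree 0.

Let $s\xi$ be the derivation of $\mathbb L(V)$ that sends $v\in V$ to the $\mathbb L(V)$-component of $\xi(v)$ in the decomposition $T(V)=\bigoplus_j\mathrm{Sym}^j\mathbb L(V)$. All derivations of $\mathbb L(V)$, including the inner ones, preserve this decomposition. Hence $s[\xi,\partial]=[s\xi,\partial]$.

If $s\xi\in F^k$, conjugate $\partial'$ by the Lie algebra automorphism $e^{-s\xi}$. This replaces $\xi$ by an element of $\xi-s\xi+F^{k+1}$. After finitely many steps we have $s\xi=0$.

Now suppose that $\partial'-\partial\in F^m$. We have
$$\partial'-\partial=\frac{e^{\operatorname{ad}\xi}-1}{\operatorname{ad}\xi}\,[\xi,\partial],$$
and the operator on the right is the identity on the associated graded. So $[\xi,\partial]\equiv\partial'-\partial$ modulo $F^{m+1}$. Applying $s$ gives $\partial'-\partial\in F^{m+1}$. By induction, $\partial'=\partial$. The automorphisms we used have the identity as linear part, which proves the proposition. ∎

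For the integral statement we use the theorem of Sullivan and Wilkerson [25, §§6, 10], [28]. Let $P$ be simply connected, with finitely many nonzero homotopy groups, all finitely generated. Then the homotopy classes of self-equivalences of $P_{\mathbb Q}$ are the rational points of a linear algebraic group. This group acts algebraically on rational homology and homotopy, and the action on homotopy has unipotent kernel. The self-equivalences of $P$ map onto an arithmetic subgroup.

**Proposition 3-2.** *Let $Y_1,Y_2,\dots$ be simply connected finite complexes whose integral homology groups are identified with one graded group $H$. Suppose there are rational equivalences $f_i:(Y_i)_{\mathbb Q}\to X_{\mathbb Q}$ such that every $f_j^{-1}f_i$ induces the identity of $H\otimes\mathbb Q$. Then, along an infinite subsequence, there are homotopy equivalences $Y_i\simeq Y_j$ inducing the identity of $H$.*

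*Proof.* We show by induction on $k$ that, after passing to a subsequence, there are a space $P$ and $k$-th Postnikov sections $u_i:Y_i\to P$ with the following properties.

(a) The self-equivalences $g_{ji}$ of $P_{\mathbb Q}$ induced by $f_j^{-1}f_i$ lie in one unipotent algebraic $\mathbb Q$-subgroup.

(b) The map $m=(u_i)_*:H\to H_*(P)$ does not depend on $i$.

For $k=1$, take $P$ to be a point. Assume the claim for $k$. The Hurewicz theorem gives $\pi_{k+1}(Y_i)=H_{k+2}(P,Y_i)$, and hence an extension
$$0\to C\to\pi_{k+1}(Y_i)\to K\to0,\qquad C=\operatorname{coker}m_{k+2},\quad K=\ker m_{k+1}.$$
Since $\mathrm{Ext}(K,C)$ is finite, we may assume that this is one extension $\pi$ for all $i$. The $k$-invariant of $Y_i$ in $H^{k+2}(P;\pi)$ evaluates on homology as the map $H_{k+2}(P)\to C\to\pi$. It is thus determined up to the finite group $\mathrm{Ext}(H_{k+1}(P),\pi)$. Passing to a subsequence again, we obtain Postnikov sections $u_i':Y_i\to P'$ with a common target, which induce the chosen identifications with $\pi$.

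The induced self-equivalences $g'_{ji}$ of $P'_{\mathbb Q}$ act on $C\otimes\mathbb Q$ through $g_{ji}$, and they act trivially on $K\otimes\mathbb Q$. By (a), there is a flag in $\pi_*(P')\otimes\mathbb Q$ that they all preserve and on whose quotients they act trivially. All self-equivalences with this property form a unipotent $\mathbb Q$-group $G$. This proves (a) for $P'$.

The maps $m_i'=(u_i')_*$ lie in the finitely generated group $\mathrm{Hom}(H,H_*(P'))$. Rationally they lie in the orbit $G(\mathbb Q)m_1'$. Let $\Gamma$ be the group of self-equivalences of $P'$ that rationalize into $G$. Arithmetic subgroups of unipotent groups are cocompact, so $G(\mathbb R)=\Gamma D$ for a compact set $D$.

After composing each $u_i'$ with an element of $\Gamma$, the real images of all the $m_i'$ lie in the compact set $Dm_1'$. They then take only finitely many values. A subsequence satisfies (b), and (a) still holds. This completes the induction.

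Now take $k$ larger than the top degree of $H$. Then $Y_i$ is equivalent to a complex of dimension at most $k$, so $u_i$ lifts through $u_j$. The map $m$ is injective, so by (b) the lift induces the identity of $H$. It is therefore a homotopy equivalence. ∎

*Proof of Theorem B.* Part (1) follows from Theorem A and Proposition 3-1.

For (2), let $M_1,M_2,\dots$ have the integral loop algebra of $M$. Theorem A gives equivalences of integral cochain algebras, and these identify $H_*(M_i;\mathbb Z)$ with $H_*(M;\mathbb Z)$. By Proposition 3-1, the hypothesis of Proposition 3-2 holds. So infinitely many $M_i$ are homotopy equivalent, and there can be no infinite sequence of distinct homotopy types.

If the identifications preserve rational Pontrjagin classes, then so do these homotopy equivalences. For $d\ge5$, surgery theory shows that only finitely many diffeomorphism types admit such an equivalence to a given manifold [5], [25, §13]. ∎

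## §4 Loop algebras of Stiefel manifolds and of a sphere bundle

*Proof of Theorem C (1).* Let $W=\mathrm{SU}(n+1)/\mathrm{SU}(k)$. The ring $H_*(\Omega W)$ is the quotient $\mathbb Z[e_{2k},\dots,e_{2n}]$ of $H_*(\Omega\mathrm{SU}(n+1))=\mathbb Z[e_2,\dots,e_{2n}]$; see [26, §5].

A cycle representing $e_{2i}$ defines a map from the free algebra $\mathbb Z[e_{2i}]$ to $C_*(\Omega\mathrm{SU}(n+1))$. Since $\Omega\mathrm{SU}(n+1)$ is a double loop space, the multiplication of its chain algebra is itself a map of $A_\infty$ algebras. We may therefore multiply these maps and project to $\Omega W$. The result is a quasi-isomorphism
$$\mathbb Z[e_{2k}]\otimes\dots\otimes\mathbb Z[e_{2n}]\to C_*(\Omega W).$$
The source is equivalent to the chain algebra of $\Omega(S^{2k+1}\times\dots\times S^{2n+1})$, and (2-1) applies. ∎

For example, $\mathrm{SU}(3)$ and $S^3\times S^5$ have the same integral loop algebra, although $Sq^2$ distinguishes them. By Theorem A their loop algebras over $\mathbb S$ differ. The next example is invisible even there.

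*Proof of Theorem C (2).* Let $\alpha\in\pi_6(S^3)$ have order 3, and let $\beta\in\pi_6(\mathrm{SO}(3))$ be its image under the double cover. Let $M$ be the $S^3$-bundle over $S^7$, with a section, whose clutching function is $\beta$.

The map $J:\pi_3(\mathrm{SO}(3))\to\pi_6(S^3)$ is onto. Hence $J\beta=\pm\alpha\circ\Sigma^3\alpha$, which generates $\pi_9(S^3)=\mathbb Z/3$ [27]. The top cell of $M$ is attached to $S^3\vee S^7$ by the sum of the Whitehead product and $J\beta$ [18]. Since Whitehead products vanish in $S^3$, no map $M\to S^3$ has degree $\pm1$ on the bottom cell. So $M\not\simeq S^3\times S^7$.

Apply $\mathbb S[\Omega-]$ to the pointed fibres. This gives a bundle of augmented ring spectra over $S^7$ with fibre $\mathbb S[\Omega S^3]$, the free algebra on $S^2$. The space of augmented endomorphisms of the fibre is $\Omega^{\infty+2}\Sigma^\infty\Omega S^3$. The bundle is therefore classified by the image of $\beta$ under a homomorphism to
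$$\pi_8^s(\Omega S^3)=\pi_6^s\oplus\pi_4^s\oplus\pi_2^s\oplus\pi_0^s=\mathbb Z/2\oplus\mathbb Z/2\oplus\mathbb Z.$$
This group has no 3-torsion, so the bundle is trivial.

The algebra $C^*(S^3;\mathbb S)$ is naturally the endomorphism algebra of the $\mathbb S[\Omega S^3]$-module $\mathbb S$. So the bundle of fibrewise cochain algebras is trivial too. Taking sections gives $C^*(M;\mathbb S)\simeq C^*(S^3\times S^7;\mathbb S)$, and Theorem A applies. ∎

## §5 The Lie bracket and formality

From now on, coefficients are rational unless stated otherwise. By [13] and [12] there are isomorphisms
$$\mathbb H_*(LM)\cong HH^*(C^*(M))\cong HH^*(C_*(\Omega M))\tag{5-1}$$
that preserve product and bracket. The following proof uses the principle that a lift of the grading operator implies formality; compare [25, §12] and [19].

*Proof of Theorem D (1).* Replace the cochain algebras by minimal $A_\infty$ models, and compute (5-1) with normalized Hochschild cochains. Taking the component of arity zero defines a ring map $\mathrm{ev}:HH^*\to H^*$. It is onto, because rational cochains have a commutative model. The proof of Lemma 2-1 applies to this map. So the given isomorphism descends to a ring isomorphism $H^*(M)\cong H^*(M')$.

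Let $\delta$ be multiplication by $j$ on $H^j$. Since $M$ is formal, $\delta$ is a Hochschild cocycle for $M$, and $\mathrm{ev}[\delta,u]=\delta(\mathrm{ev}\,u)$ for all $u$. Its image is represented by a cocycle $\xi=\xi_0+\xi_1+\cdots$ for $M'$ with the same property. Here $\xi_k$ has arity $k$ and degree $1-k$. As $\xi_0\in H^1(M')=0$, we have $\mathrm{ev}[\xi,u]=\xi_1(\mathrm{ev}\,u)$. Thus $\xi_1=\delta$.

Regard $\xi$ and the structure $m=m_2+m_3+\cdots$ of $M'$ as commuting coderivations of the bar construction. Since $[\delta,\xi_k]=(1-k)\xi_k$, conjugation by $\exp(\xi_k/(1-k))$ removes $\xi_k$ and leaves the lower terms unchanged. Do this for $k=2,3,\dots$ in turn.

We obtain an isomorphic $A_\infty$ structure $m$ that commutes with $\delta$. But $[\delta,m_k]=(2-k)m_k$, so $m=m_2$. Hence $C^*(M')\simeq H^*(M')\cong H^*(M)\simeq C^*(M)$, and Proposition 3-1 finishes the proof. ∎

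## §6 A family of Lie algebras with one outer derivation

Let $V$ have basis $x_1,x_2,x_3$, placed in degree 4. In the free Lie algebra $\mathbb L(V)$ put
$$F_1=[x_2,x_3],\qquad F_2=[x_3,x_1],\qquad F_3=[x_1,x_2].$$
Let $A(p)$ be a symmetric $3\times3$ matrix of rational quadratic forms $A_{ab}(p)=A_{ab}^{kl}p_kp_l$, with $A_{ab}^{kl}=A_{ab}^{lk}$. Repeated indices are summed, and $\epsilon$ is the alternating symbol. For $t\in\mathbb Q$ define
$$\begin{aligned}
G_a&=A_{ab}^{kl}[x_k,[x_l,F_b]]+\tfrac t2\,\epsilon_{abc}[F_b,F_c],\\
r_j&=\epsilon_{jka}[x_k,G_a]-A_{ab}^{jl}[F_a,[x_l,F_b]].
\end{aligned}\tag{6-1}$$
The Jacobi identity gives
$$\epsilon_{jka}[x_j,[x_k,G_a]]=[F_a,G_a]=A_{ab}^{kl}[F_a,[x_k,[x_l,F_b]]].$$
Together with the symmetry of $A$, this shows that $[x_j,r_j]=0$. So we have a differential graded Lie algebra
$$\mathcal L_t=\mathbb L(x_j,y_j,z),\qquad \partial y_j=r_j,\quad \partial z=[x_j,y_j],\qquad |y_j|=21,\quad |z|=26.$$
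We give $x_j,y_j,z$ the *lengths* $1,5,6$. Put
$$L=L_t=\mathbb L(V)/(r_1,r_2,r_3),\qquad U=U(L),\qquad I=[L,L],\qquad N=I/[I,I].$$
Then $N$ is a module over $P=\mathrm{Sym}(V)$.

The assertions about $L$ in this section are unaffected by extension of scalars, and we prove them over $\mathbb C$. For $p\in\mathbb C^3$, let $p^\perp$ be its orthogonal space under the bilinear dot product.

**Lemma 6-1.** *The rational matrix $A$ can be chosen with the following properties.*

(1) *The discriminant of the form $A(p)|_{p^\perp}$ defines a smooth sextic $C\subset\mathbb P^2$. Along $C$ the form has a one dimensional kernel, spanned by a vector $\Phi(p)$.*

(2) *There are three distinct collinear points of $C$ at which the vectors $\Phi$ are linearly independent.*

*Proof.* The planes $p^\perp$ form a bundle $\mathcal E$ of degree $-1$. The restricted forms are sections of $\mathrm{Sym}^2\mathcal E^*\otimes\mathcal O(2)$, so the discriminant has degree 6. These sections generate the bundle, which has rank 3. By Bertini's theorem, a general one vanishes nowhere and is transverse to the locus of forms of rank one. Thus (1) holds on a dense Zariski open set.

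Next take $A_{33}=p_1^2+p_2^2$, $A_{23}=A_{32}=p_2(p_1+p_2)$, $A_{22}=2p_2^2$, and all other entries zero. On the line $p_3=0$, use the basis $(0,0,1)$, $(-p_2,p_1,0)$ of $p^\perp$. The discriminant is then $p_1^2p_2^2(p_1-p_2)^2$. At its three zeros the form has rank one, with kernels spanned by $(0,1,0)$, $(1,0,0)$ and $(1,-1,1)$.

These vectors are independent. Every nearby matrix has zeros on the same line near these three, with nearby kernels. Choose a nearby rational matrix satisfying (1). ∎

Fix such an $A$. Let $\hat C\subset\mathbb C^3\setminus\{0\}$ be the cone over $C$. It is a smooth irreducible surface.

**Lemma 6-2.** *The homology of $\mathcal L_t$ is $L$, and $I$ is a free Lie algebra. The module $N$ has no socle, and away from the origin it is a line bundle on $\hat C$.*

*Proof.* Map $\mathbb L(V)$ to the Lie algebra with basis $h,e$ and $[h,e]=e$ by $x_j\mapsto p_jh+\theta_je$. Then $(r_1,r_2,r_3)$ maps to $(\mathbf J(p)\theta)\,e$, where
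$$\mathbf J(p)\,\theta=p\times\big(A(p)(p\times\theta)\big).\tag{6-2}$$
So the symmetric matrix $\mathbf J$ is the abelianized Fox Jacobian of the relations. It does not depend on $t$.

The kernel $\mathcal I$ of $\mathcal L_t\to V$ is free as a graded Lie algebra. By the Magnus embedding, the homology of its abelianization is the homology in positions $1,2,3$ of the complex
$$P\xrightarrow{\ x\ }P^3\xrightarrow{\ \mathbf J\ }P^3\xrightarrow{\ x^T\ }P,$$
whose last term is in position 0.

Since $\mathbf J$ has generic rank 2, its kernel is $Px$. The only homology in those positions is therefore $\ker x^T/\operatorname{im}\mathbf J$, and it is represented by elements of $\mathbb L(V)$. The free Lie algebra on such representatives maps to $\mathcal I$ by a quasi-isomorphism on indecomposables, hence by a quasi-isomorphism. This proves the first two assertions and shows that $N=\ker x^T/\operatorname{im}\mathbf J$.

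Both $\ker x^T$ and $\operatorname{im}\mathbf J\cong P^3/Px$ have depth 2 at the origin, so $N$ has positive depth there. Elsewhere, (6-2) identifies $N$ with the cokernel of the form $A(p)|_{p^\perp}$. ∎

Since $U(\mathcal L_t)\to U$ is a quasi-isomorphism, we obtain a free resolution
$$0\to U\to U^3\to U^3\to U\to\mathbb Q\to0\tag{6-3}$$
with generators of lengths $6,5,1,0$. In particular, the Hilbert series of $U$ does not depend on $t$. The cohomology of a graded module is graded by the change in length, which we call the *weight*. By (6-3), the filtrations used below are finite in each weight.

**Lemma 6-3.** (1) *Let $N'$ be a finitely generated graded $P$-module without socle that agrees with $N$ away from the origin. Then $N'\otimes N'$ is torsion free for the diagonal action of $P$.*

(2) *$H^0(L;N^{\otimes k})=H^1(L;N^{\otimes k})=0$ for $k\ge2$. Consequently $H^1(L;[I,I])=0$.*

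*Proof.* (1) The module $N'$ embeds in the function field $K$ of $\hat C$. So $N'\otimes N'$ embeds in the domain $K\otimes_{\mathbb C}K$. The diagonal map from $P$ to this domain is injective, because addition $\hat C\times\hat C\to\mathbb C^3$ is dominant.

(2) Let $k=2$. Part (1) gives $H^0=0$. It also gives $\mathrm{Hom}_P(N,N\otimes N)=0$, since $N$ is torsion. The inflation-restriction sequence then gives
$$H^1(L;N\otimes N)=\mathrm{Ext}^1_P(\mathbb C,N\otimes N).$$
This group vanishes if the $P\otimes P$-module $N\otimes N$ has depth at least 2 at every point of its support on the antidiagonal $\{(p,-p)\}$. At the origin its depth is twice that of $N$. At the other points it is a line bundle on the smooth fourfold $\hat C\times\hat C$, which the antidiagonal meets in codimension 2.

For $k>2$, filter the last $k-2$ factors by length. The quotients are sums of copies of $N\otimes N$. Finally, $I$ is free, so the quotients of its lower central series from $[I,I]$ on are direct summands of the modules $N^{\otimes k}$ with $k\ge2$. ∎

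Let $\mathbb C_p$ be the one dimensional module on which $x_j$ acts by $p_j$. By (6-3), its cohomology is that of the complex $\mathbb C\to\mathbb C^3\to\mathbb C^3\to\mathbb C$ with maps $p$, $\mathbf J(p)$, $p^T$. For $p\in\hat C$, both $H^1$ and $H^2$ are one dimensional. The first equals $\mathrm{Hom}_P(N,\mathbb C_p)$, and it is spanned by a vector $\theta(p)$ with $p\times\theta(p)=\Phi(p)$.

Let $T$ be the variety of linearly independent pairs $(p,q)$ with $p,q,p+q\in\hat C$. It is a $\mathbb C^*$-bundle over the variety of ordered triples of distinct collinear points of $C$. Triples on lines transverse to $C$ are dense in the latter. The monodromy group of a transverse line section is the full symmetric group [1, III.1]. Hence $T$ is irreducible.

**Lemma 6-4.** *For all $t$ with at most one exception, the cup product*
$$H^1(L;\mathbb C_p)\otimes H^1(L;\mathbb C_q)\to H^2(L;\mathbb C_{p+q})$$
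*is nonzero on a dense open subset of $T$.*

*Proof.* Consider the Borel subalgebra of $\mathfrak{sl}_3$, with basis $h_1,h_2,e_1,e_2,[e_1,e_2]$ and $[h_i,e_j]=\delta_{ij}e_j$. Send
$$x_j\mapsto p_jh_1+q_jh_2+\theta_j(p)e_1+\theta_j(q)e_2.$$
Each $r_j$ maps to a multiple of $[e_1,e_2]$, and the vector of coefficients represents the cup product up to sign. By (6-1), this vector is
$$\rho+t\,(p+q)\times\big(\Phi(p)\times\Phi(q)\big),$$
where $\rho$ does not depend on $t$.

The dot product with $\theta(p+q)$ kills the image of $\mathbf J(p+q)$. On our vector it takes the value
$$\rho\cdot\theta(p+q)-t\det\big(\Phi(p),\Phi(q),\Phi(p+q)\big).$$
At the triple of Lemma 6-1 (2), this vanishes for at most one $t$. Nonvanishing is an open condition on the irreducible variety $T$. ∎

We discard the exceptional value of $t$. The next proof adapts the idea of Coleman and Mandula [10] that a quantity conserved in all interactions must be linear in the momentum.

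**Proposition 6-5.** *$H^0(L;L)=0$, and $H^1(L;L)$ is spanned by the Euler derivation, which multiplies each element by its length.*

*Proof.* No nonzero linear form annihilates $N$, so a central element lies in $I$. A free Lie algebra of rank greater than one has no centre. Thus $H^0(L;L)=0$.

Let $D$ be a nonzero derivation of weight $k$. Necessarily $k\ge0$. If $k=0$, then $D$ generates a one-parameter group of automorphisms. These preserve $\hat C$, which is the set of $p\ne0$ with $H^1(L;\mathbb C_p)\ne0$. A smooth sextic has only finitely many projective automorphisms, so $D$ is scalar on $V$.

Now let $k\ge1$. We show in two steps that $D$ is inner.

*Step 1. After subtracting an inner derivation, $D$ acts trivially on $N$.* Since $D(L)\subset I$, the derivation acts on $H^*(L;\mathbb C_p)$ and satisfies the Leibniz rule for cup products. Let $\varphi(p)$ and $\psi(p)$ be the scalars by which it acts on $H^1$ and $H^2$.

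The action comes from a $P$-linear endomorphism of the complex in Lemma 6-2, whose entries have degree $k$. So $\varphi$ and $\psi$ are regular functions on $\hat C$, homogeneous of degree $k$. By Lemma 6-4 and continuity,
$$\varphi(p)+\varphi(q)=\psi(p+q)\qquad\text{for all }(p,q)\in T.\tag{6-4}$$

If $k=1$, then $\varphi$ is a section of $\mathcal O_C(1)$ and hence a linear form. We make it zero by subtracting $\operatorname{ad}x$ for a suitable $x\in V$.

Suppose that $k\ge2$, and let $v\in\hat C$ be general. The tangent line to $C$ at $[v]$ meets $C$ in four further distinct points. Let $[w]$ be one of them. Approximating the tangent by secants through $[v]$, we find $v',w'\in\hat C$ with $v'-v=\sigma w'$, where $\sigma\to0$ and $w'\to w$. Equation (6-4) for the pair $(v',-v)$ reads
$$\varphi(v')+(-1)^k\varphi(v)=\sigma^k\psi(w').$$

For even $k$, the limit gives $\varphi(v)=0$. For odd $k$, we divide by $\sigma$ and obtain $d\varphi_v(w)=0$. Two choices of $[w]$ span the tangent plane of $\hat C$ at $v$, so $k\varphi(v)=d\varphi_v(v)=0$.

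In every case $\varphi=0$. Thus the $P$-linear endomorphism that $D$ induces on $N$ vanishes on all fibres over $\hat C$. By Lemma 6-2 it is zero.

*Step 2. Such a derivation is inner.* Let $a_i\in N$ be the class of $Dx_i$. Applying $D$ to $[x_i,x_j]$ gives $x_ia_j=x_ja_i$. So $N'=N\oplus\mathbb Cs$, with $x_is=a_i$, is a $P$-module.

Suppose that this extension does not split. Then $N'$ has no socle. The derivation induces a map $\kappa:N\to[I,I]/[I,[I,I]]=\Lambda^2N$, and
$$\kappa(x_in)=x_i\kappa(n)+a_i\wedge n.$$
It follows that $n\mapsto s\wedge n+\kappa(n)$ is an injective $P$-linear map $N\to\Lambda^2N'$. This is impossible, because the source is torsion and the target is torsion free by Lemma 6-3 (1).

Hence $a_i=x_in$ for some $n\in N$. After adding an inner derivation, $D$ takes values in $[I,I]$. It is then inner by Lemma 6-3 (2). ∎

**Proposition 6-6.** *Each $L_t$ is isomorphic, as a graded Lie algebra, to only finitely many $L_{t'}$.*

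*Proof.* Let $R_t$ be the span of the $r_j$. An isomorphism is given by an element of $\mathrm{GL}(V)$ that carries $R_t$ to $R_{t'}$. This element preserves $C$, so it lies in a fixed finite set modulo scalars. It therefore suffices to show that the spaces $R_t$ are distinct.

If $R_t=R_{t'}$ with $t\ne t'$, then $R_t$ contains the coefficients of $t$ in the $r_j$. These have zero Fox Jacobian. By the proof of Lemma 6-4 they are not all zero. But no nontrivial constant combination of the rows of $\mathbf J$ vanishes, since $\ker\mathbf J=Px$. This is a contradiction. ∎

## §7 BV algebra structure on the loop homology of $M_t$

The rational space with Quillen model $\mathcal L_t$ has the cohomology ring of the connected sum of three copies of $S^5\times S^{22}$. By the theorem of Sullivan and Barge [25, §13], [2], a simply connected rational Poincaré space whose dimension is at least 5 and not divisible by 4 is the rationalization of a closed smooth simply connected manifold. We thus obtain 27-manifolds $M_t$.

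By Lemma 6-2, the homotopy Lie algebra of $M_t$ is $L_t$, and $C_*(\Omega M_t)\simeq U$. So (5-1) gives
$$\mathbb H_*(LM_t)=\bigoplus_{s=0}^3\mathbb H^s,\qquad \mathbb H^s=HH^s(U)=H^s(L;U^{\mathrm{ad}})=\bigoplus_{j\ge0}H^s(L;\mathrm{Sym}^jL).\tag{7-1}$$
A class of weight $\ell$ in $\mathbb H^s$ has degree $4\ell-s$. We name the following classes.

- $E\in\mathbb H^1$ is the Euler derivation, with its sign chosen so that $\{E,u\}=-\ell u$ in weight $\ell$.
- Each $c\in V^*=H^1(L;\mathbb Q)$ is a class of weight $-1$ in $\mathbb H^1$. It corresponds to the derivation $\partial_c$ of $U$ with $\partial_cx=c(x)$.
- $B=\mathbb H^3$. Its part of weight $-6$ is spanned by the class $\mathrm{pt}$ of a point.

We have $cc'=0$, because $H^2(L;\mathbb Q)$ lies in weight $-5$. We also have $\{c,c'\}=0$, because the derivations $\partial_c$ commute.

**Lemma 7-1.** *We have $\mathbb H^0=\mathbb Q$ and $\mathbb H^1=V^*\oplus\mathbb QE$. The operator $\Delta$ preserves weight and lowers $s$ by one. For $u$ of weight $\ell$,*
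$$\Delta(Eu)+E\,\Delta u=(\ell+6)\,u.\tag{7-2}$$

*Proof.* For $j\ge1$, the module $\mathrm{Sym}^jL$ is a direct summand of $L\otimes Z$, where $Z=L^{\otimes(j-1)}$. Filtering $Z$ by length gives a spectral sequence
$$H^*(L;L)\otimes Z\Rightarrow H^*(L;L\otimes Z),\qquad d_1(\eta\otimes z)=\pm\sum_i c_i\eta\otimes x_iz,$$
where the $c_i$ are dual to the $x_i$. Since $H^0(L;L)=0$, no positive tensor power of $L$ has invariants. So $\mathbb H^0=\mathbb Q$.

The statement about $\Delta$ now follows from degrees and $\Delta1=0$. In particular, $\Delta E$ is a scalar, and $\Delta c=0$. Also $\Delta\,\mathrm{pt}=0$, since $\mathbb H^2$ starts in weight $-5$.

By (1-1), the left side of (7-2) equals $(\ell+\Delta E)u$. Taking $u=\mathrm{pt}$ shows that $\Delta E=6$, which proves (7-2). Taking $u=c$ gives $\Delta(Ec)=5c$. So the classes $Ec_i$ are linearly independent.

Let $j\ge2$. Then $Z$ has no invariants, so $d_1$ is injective on $H^1(L;L)\otimes Z=E\otimes Z$. Hence $H^1(L;\mathrm{Sym}^jL)=0$. The terms $j=0,1$ of (7-1) give $V^*$ and $\mathbb QE$. ∎

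**Theorem 7-2.** *The loop homology of $M_t$ is*
$$\mathbb H_*(LM_t)=\mathbb Q1\ \oplus\ (V^*\oplus\mathbb QE)\ \oplus\ (EV^*\oplus\Delta B)\ \oplus\ B,$$
*and the kernel of $\Delta$ on $B$ is $\mathbb Q\,\mathrm{pt}$. For $c,c'\in V^*$ and $b\in B$ of weight $\ell$,*
$$\begin{gathered}
\Delta E=6,\qquad\Delta c=0,\qquad\Delta(Ec)=5c,\\
cc'=E^2=0,\qquad E\,\Delta b=(\ell+6)\,b,\qquad c\,\Delta b=-\{c,b\}.
\end{gathered}$$
*Consequently the BV algebra is determined by the graded vector space $B$ together with the commuting operators $\{c,-\}$.*

*Proof.* Let $u\in\mathbb H^2$ have weight $\ell$. Then $\ell\ge-5$, and $\Delta u\in\mathbb H^1\cap\ker\Delta=V^*$. By (7-2), $u\in\Delta B+EV^*$. This sum is direct, because $\Delta$ kills the first summand and is injective on the second.

Since $\mathbb H^4=0$, we have $Eb=cb=0$. Equations (7-2) and (1-1) then give the last two formulas, and the first of these identifies the kernel of $\Delta$ on $B$. All other products follow from graded commutativity, associativity, and the vanishing of $\mathbb H^s$ for $s>3$. ∎

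Put $S=\mathrm{Sym}(V^*)$, a polynomial ring in three variables, with graded maximal ideal $\mathfrak n$. It acts on loop homology through the operators $\{c,-\}$.

**Proposition 7-3.** *Up to isomorphism, the graded $S$-module $B$ does not depend on $t$.*

*Proof.* We first treat the Hilbert series, by an Euler characteristic argument as in [17]. By [15] we have $H_*(LM_t)\cong HH_*(U)$. Comparing degrees identifies $HH_q(U)$ with $\mathbb H^{3-q}$. In positive length, $HH_q(U)\cong HC_q(U)\oplus HC_{q-1}(U)$, because $U$ is graded [15].

By Lemma 7-1, the graded dimensions of $HC_q(U)$ for $q\ge1$ are therefore independent of $t$. In each length, the Euler characteristic of Connes' cyclic complex depends only on the Hilbert series of $U$. So the Hilbert series of $HC_0(U)=HH_0(U)\cong B$ is independent of $t$.

For the module structure, compute (7-1) by the complex $U\to U^3\to U^3\to U$ obtained from (6-3). The translations $x\mapsto x+c(x)$ fix the elements $x\otimes1-1\otimes x$ of $U\otimes U^{\mathrm{op}}$. Hence $\{c,-\}$ is induced, up to sign, by applying $\partial_c$ to each term of the complex.

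By the Poincaré–Birkhoff–Witt theorem, $U\cong\mathrm{Sym}(V)\otimes\mathrm{Sym}(I)$, and $\partial_c$ differentiates the first factor. So the graded dual $F=U^\vee$ is a free $S$-module. Dualizing the end of the complex, with the appropriate shifts, gives an exact sequence
$$0\to B^\vee\to F\to F^3\to Q\to0.\tag{7-3}$$
The cokernel $Q$ contains $(\mathbb H^2)^\vee$, and the quotient by this submodule embeds in a free module.

The splitting $\mathbb H^2=\Delta B\oplus EV^*$ is one of $S$-modules. Indeed, $\{c,-\}$ commutes with $\Delta$ up to sign, and $\{c,Ec'\}=\pm cc'=0$. The dual of $\Delta B$ embeds in $B^\vee\subset F$, so it is torsion free. Therefore the $\mathfrak n$-torsion of $Q$ is $(EV^*)^\vee$. This is a trivial module $\mathbb Q^3$, lying in one degree that does not depend on $t$.

By (7-3), $B^\vee$ has projective dimension at most one, and
$$H^2_{\mathfrak n}(B^\vee)\cong H^0_{\mathfrak n}(Q)=\mathbb Q^3,\qquad \mathrm{Tor}_1^S(B^\vee,\mathbb Q)\cong\mathrm{Tor}_3^S(Q,\mathbb Q)\cong\mathbb Q^3.$$
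So the minimal resolution of $B^\vee$ has three relations. They involve only finitely many generators. Hence $B^\vee$ is the direct sum of a free module and a finitely generated module $B'$, which has a minimal resolution $0\to K_1\to K_0\to B'\to0$.

By local duality, $\mathrm{Ext}^1_S(B',S)$ is the trivial module $\mathbb Q^3$ in a fixed degree. The map $K_0^*\to K_1^*$ is a presentation of this module. It is therefore the sum of three copies of $(c_1,c_2,c_3):S^3\to S$ and a zero map from a free module. Dualizing back, we obtain
$$B^\vee\cong\big(S^3/S\cdot(c_1,c_2,c_3)\big)^{\oplus3}\oplus(\text{a free module}),$$
where the degrees in the first summand are fixed. The Hilbert series then determines the free summand. ∎

*Proof of Theorem D (2).* By Theorem 7-2 and Proposition 7-3, all the manifolds $M_t$ have isomorphic rational BV algebras. By Proposition 6-6, infinitely many of them have pairwise nonisomorphic rational homotopy Lie algebras. ∎

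*Remark.* By Theorem B, these manifolds have pairwise inequivalent rational loop algebras. The parameter $t$ is thus recorded, up to finitely many possibilities, in the higher $A_\infty$ operations of the loop product.
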